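\documentclass[reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\HH}{\mathbb H}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}
\newcommand{\fM}{\mathfrak M}\newcommand{\fX}{\mathfrak X}\newcommand{\fB}{\mathfrak B}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Frob}{Frob}
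\DeclareMathOperator{\im}{im}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rk}{rk}

\title{Negative bundles, the Macdonald kernel and a de Rham description of the weight filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $k$-point Macdonald kernel is a sum of products of $k$ modified Macdonald polynomials, tied to the character varieties of the sphere with $k$ punctures. We give a geometric meaning to each power of $t$ in its logarithm. We regard a generic character variety as a moduli space of logarithmic connections on bundles of degree $-d$, and consider the open subset on which the bundle has no summand of positive degree. We show that this open subset has pure cohomology, and that restriction maps the classes whose weight exceeds their degree by at most $2d$ isomorphically onto it. The whole weight filtration, which is defined on the Betti side, is thus split by the Birkhoff--Grothendieck type of the underlying bundle. When one of the eigenvalues is simple, we obtain a stratification of the moduli space of connections whose $d$-th stratum has the coefficient of $t^d$ as its Poincar\'e polynomial, up to a power of $q$.
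\end{abstract}

\maketitle

\section{Introduction}

The modified Macdonald polynomials $\tilde H_\lambda(X;q,t)$ are Schur positive \cite{Hai}, and much work has gone into breaking this positivity into smaller pieces. In \cite{La}, Lapointe does so by adding non-symmetric variables, together with a cyclic operator that passes from one degree to the next. In geometry, these two ingredients are a flag at a point of a curve and a Hecke modification along that flag. In this article we use them to take apart, one power of $t$ at a time, the $k$-point kernel
\begin{equation}\label{kernel}
\Omega=\sum_\lambda\frac{\tilde H_\lambda(X_1;q,t)\cdots\tilde H_\lambda(X_k;q,t)}
{\prod_{s\in\lambda}(q^{a(s)+1}-t^{\ell(s)})(q^{a(s)}-t^{\ell(s)+1})},
\qquad \HH=(q-1)(1-t)\Log\Omega .
\end{equation}
Here $a(s)$ and $\ell(s)$ are the arm-length and leg-length, and $\Log$ is the plethystic logarithm. When $k=2$, the Cauchy identity gives $\HH=h_1(X_1)h_1(X_2)$.

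For larger $k$, let $\mu=(\mu^1,\dots,\mu^k)$ be a tuple of compositions of $n$, and let $\HH_\mu(q,t)$ be the Hall scalar product of $\HH$ with $h_{\mu^1}(X_1)\cdots h_{\mu^k}(X_k)$. Let $\cM$ be the variety of rank $n$ local systems on $\PP^1\setminus\{p_1,\dots,p_k\}$ whose local monodromies lie in generic semisimple conjugacy classes with multiplicities $\mu$. It is smooth, of dimension $2\delta_\mu$ say, or empty. Its cohomology is not pure, and we let
$$
W^{(e)}=\bigoplus_j W_{2j+2e}H^{2j}(\cM,\Q)
$$
be the span of the even classes whose weight exceeds their degree by at most $2e$. Hausel, Letellier and Rodriguez-Villegas \cite{HLV} predicted that the coefficient of $t^e$ in $\HH_\mu$ records the graded dimension of $W^{(e)}/W^{(e-1)}$. Our question is whether these pieces are themselves the cohomology of something.

Choose logarithms $\xi$ of the eigenvalues of the local monodromies. Their sum, with multiplicities, is an integer $d$. The Riemann--Hilbert correspondence identifies $\cM$ with a moduli space $M_\xi$ of logarithmic connections $(E,\nabla)$ with $\deg E=-d$. This identification is transcendental, so it has no reason to respect weights. Say that $E\simeq\bigoplus\cO(m_i)$ is \emph{negative} if $m_i\le0$ for all $i$, and let $M_\xi^-\subseteq M_\xi$ be the Zariski open subset where $E$ is negative.

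\begin{theorem}\label{main}
For every $n$, $k$ and $\mu$, every generic choice of eigenvalues, and every choice of logarithms with $d\geq0$, the cohomology of $M^-_\xi$ is pure and vanishes in odd degrees. Moreover, restriction gives an isomorphism
$$
W^{(d)}\xrightarrow{\ \sim\ }H^*(M_\xi^-,\Q),
$$
and
\begin{equation}\label{poincare}
\sum_i\dim H_c^{2i}(M^-_\xi)\,q^i=q^{\delta_\mu}\sum_{e\le d}[t^e]\,\HH_\mu(q,t).
\end{equation}
\end{theorem}

Suppose that one of the eigenvalues is simple. Increasing its logarithm by one replaces $E$ by a subsheaf of colength one. This identifies all the $M_\xi$'s obtained in this way with a single variety $M$, and the $M^-_\xi$'s become open subsets $U_0\subseteq U_1\subseteq\cdots$ that exhaust $M$. We set $U_{-1}=\emptyset$.

\begin{corollary}\label{strata}
The ideals $\ker(H^*(M)\to H^*(U_d))$ form a decreasing filtration opposite to the filtration $W^{(d)}$. The compactly supported cohomology of $U_d\setminus U_{d-1}$ is pure and dual to $W^{(d)}/W^{(d-1)}$. Its Poincar\'e polynomial is $q^{\delta_\mu}[t^d]\,\HH_\mu(q,t)$.
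\end{corollary}

When $d=0$, the bundle is trivial and $M^-_\xi$ is a space of Fuchsian systems, that is, a quiver variety. In that case Theorem~\ref{main} is the statement predicted by Hausel's purity conjecture \cite{Hau}, \cite[Section 1.3]{HLV}. The pure part of the cohomology was studied by McGerty and Nevins \cite{MN}, and Schiffmann and Vasserot \cite{SV} recently proved the purity conjecture for curves without punctures. We know of no earlier statement, even conjectural, for $d>0$. The closest analogue is the description of perverse filtrations by restriction to flags of subvarieties \cite{dCM}. Through the $P=W$ theorem, that description concerns the Hitchin fibration, whereas ours only involves the bundle underlying a connection.

The specializations of the formula of \cite{HLV} to the $E$-polynomial and to the Poincar\'e polynomial were established in \cite{HLV} and \cite{Me2} respectively; see \cite{Me3} for a survey. Our proof has to determine the dimensions of the $W^{(e)}$'s, and so it passes through the genus zero case of that formula. The object of the article is however Theorem~\ref{main}, which does not follow from a formula for dimensions. We should also say plainly what is not done here: we do not treat curves of higher genus, and we do not prove the conjectures of \cite{La}.

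The proof rests on Mellit's count of negative bundles with a nilpotent endomorphism \cite{Me2}. We also use Schiffmann's stratification by Jordan type \cite{Sch}, the method of Crawley-Boevey and Van den Bergh \cite{CBV} in the cohomological form given to it by Davison \cite{Dav}, Shende's argument on weights \cite{She}, and tautological generation \cite{Mar,LL}. The sheaf argument of Section~\ref{secV} is modelled on cohomological integrality \cite{DM}. The difficulty is that $M^-_\xi$ is in general not semiprojective, so that the usual proofs of purity do not apply. We get around it by an induction on the rank which only yields inequalities. A single known specialization then forces all of them to be equalities.

The article is organized as follows. Section~\ref{secback} contains the background on character varieties and connections. In Section~\ref{secnil}, we show that the stack of negative bundles with a nilpotent endomorphism is pure. In Section~\ref{secV}, we extract from its cohomology certain spaces $V_{n,d}$, which are related to connections in Section~\ref{secconn}. The main theorem is proved for complete flags in Section~\ref{secfull}, and in general in Section~\ref{secgen}. A technical lemma on weights is left to Appendix~\ref{app}.

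\section{Character varieties and connections}\label{secback}

Cohomology has rational coefficients. All our stacks are quotients of schemes of finite type by products of general linear groups. Their cohomology, with or without compact supports, is defined using finite-dimensional approximations of the Borel construction. We assume that $k\geq2$. This is harmless, since a puncture with $\mu^i=(n)$ and trivial monodromy changes neither $\cM$ nor $\HH_\mu$.

Let $I=\{1,\dots,k\}\times\{1,\dots,n\}$, on which the group $\fS=S_n^k$ acts. The type $\mu$ cuts $I$ into blocks and determines a Young subgroup $\fS_\mu$. We omit $\mu$ from the notation when all its parts are equal to $1$, and we then speak of \emph{complete flags}. We have
$$
\delta_\mu=1-n^2+\frac12\sum_i\Bigl(n^2-\sum_r(\mu^i_r)^2\Bigr).
$$
A subset $B\subseteq I$ is \emph{balanced} if it has the same number of elements over each puncture. For $\xi\in\C^I$, we let $\xi(B)=\sum_{a\in B}\xi_a$.

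It will be useful to treat connections ($\hbar=1$) and Higgs fields ($\hbar=0$) together.

\begin{definition}
Let $\xi\in\C^I$ be constant on the blocks of $\mu$, with $\xi(I)=\hbar d$. If $\hbar=1$, we say that $\xi$ is generic when $\xi(B)\notin\Z$ for every nonempty proper balanced $B$, and $\xi_a-\xi_b\notin\Z$ whenever $a$ and $b$ lie in distinct blocks over the same puncture. If $\hbar=0$, we only consider complete flags, and we impose the same conditions with $\Z$ replaced by $\{0\}$.
\end{definition}

Let $D=p_1+\cdots+p_k$. For generic $\xi$, let $\fM_{\mu,d}$ be the stack of bundles $E$ of rank $n$ and degree $-d$, with a flag of type $\mu^i$ in each fibre $E_{p_i}$, and with an $\hbar$-connection $\nabla:E\to E\otimes\omega(D)$. The residues are required to preserve the flags and to act on their graded pieces by the scalars $\xi_a$. Let $\fM^-_{\mu,d}$ be the open substack where $E$ is negative.

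These stacks are smooth of dimension $2\delta_\mu-1$, or empty. By genericity and the residue theorem, $\nabla$ preserves no nonzero proper subbundle. Consecutive degrees in the splitting type of $E$ therefore differ by at most $k-2$, which gives
\begin{equation}\label{large}
\fM^-_{\mu,d}=\fM_{\mu,d}\qquad\text{if } d\ge kn^2 .
\end{equation}

When $\hbar=1$, the Riemann--Hilbert correspondence \cite{De1} identifies $\fM_{\mu,d}$ analytically with the stack $\fX_\mu$ of local systems with semisimple local monodromies of eigenvalues $\zeta_a=\exp(-2\pi\sqrt{-1}\,\xi_a)$. The stack $\fX_\mu$ is a $\mathbb G_m$-gerbe over $\cM$, and
\begin{equation}\label{gerbe}
H^*(\fX_\mu)=H^*(\cM)\otimes\Q[u]
\end{equation}
as mixed Hodge structures, where $u$ is the first Chern class of the fibre at a base point. The same decomposition holds for $\fM^-_{\mu,d}$ and $M^-_\xi$, compatibly with restriction. We can thus work with stacks throughout.

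Define integers $b_\mu(j,e)$ and $w_\mu(j,e)$ by
$$
\frac{\HH_\mu(q,t)}{q-1}=\sum_{j,e}b_\mu(j,e)\,q^{\delta_\mu-1-j}t^e,\qquad
w_\mu(j,e)=\dim \mathrm{gr}^W_{2j+2e}H^{2j}(\fX_\mu),
$$
where we expand in powers of $q^{-1}$. Both vanish when $e<0$.

\begin{theorem}[{\cite{Me1}, \cite[Theorem 1.2.3]{HLV}}]\label{Epoly}
We have $\HH_\mu\in\Z[q,t]$. The $E$-polynomial of $\cM$ only depends on $q=xy$, and is equal to $q^{\delta_\mu}\HH_\mu(q,q^{-1})$.
\end{theorem}

The following consequence is what will turn inequalities into equalities.

\begin{lemma}\label{squeeze}
Suppose that $H^*(\fX_\mu)$ vanishes in odd degrees, and that
$$
C(j,d):=\sum_{e\le d}\bigl(w_\mu(j,e)-b_\mu(j,e)\bigr)\ \ge\ 0
$$
for all $j\in\Z$ and $d\ge0$. Then $w_\mu=b_\mu$.
\end{lemma}

\begin{proof}
There is no cancellation in the $E$-polynomial. Theorem~\ref{Epoly} and Poincar\'e duality thus give $\sum_{j+e=m}(w_\mu-b_\mu)(j,e)=0$ for all $m$. Hence
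$$
\sum_{j+d=m}C(j,d)=\sum_{j+e\le m}(w_\mu-b_\mu)(j,e)=0,
$$
the sums being finite. A vanishing sum of non-negative terms has all its terms equal to zero.
\end{proof}

We now introduce the tautological ring
$$
R=\Q[\,x_a\ (a\in I),\ \gamma_2,\gamma_3,\dots],\qquad \deg x_a=2,\quad\deg\gamma_m=2m-2 .
$$
The group $\fS$ permutes the $x_a$'s and fixes the $\gamma_m$'s. The \emph{excess} of a monomial is its number of factors $\gamma_m$, and $R_{\le e}$ is the span of the monomials of excess at most $e$. The ring $R^{\fS_\mu}$ maps to the cohomology of any family of bundles with flags of type $\mu$. The $x_a$'s stand for the Chern roots of the graded pieces of the flags, and $\gamma_m$ is sent to $\int_{\PP^1}\ch_m(E)$.

\begin{remark}\label{hecke}
If $\xi_a$ is a simple eigenvalue of the residue at $p_i$, we can replace $E$ by the kernel of its projection onto the corresponding eigenline. This Hecke modification is an isomorphism $\fM_{\mu,d}\simeq\fM_{\mu,d+1}$ which increases $\xi_a$ by $\hbar$. It preserves the $x$'s, and it subtracts $x_a^{m-1}/(m-1)!$ from $\gamma_m$.
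\end{remark}

\begin{theorem}[\cite{LL}]\label{generation}
For complete flags, $\hbar=0$ and $\xi$ generic, the map $R\to H^*(\fM_d)$ is surjective.
\end{theorem}

This extension of Markman's theorem \cite{Mar} is the combination of Theorem~1.2 (generation of the pure part) and Section~3.3 (purity) of \cite{LL}; see the end of Section~1.1 there for several punctures. It is stated there for $d$ coprime to $n$, to which case we can reduce by Remark~\ref{hecke}. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{weights}
For $\hbar=1$ and $\xi$ generic, the image of $R^{\fS_\mu}_{\le e}$ in $H^{2j}(\fX_\mu)$ is contained in $W_{2j+2e}$.
\end{lemma}

Let $\fB_{\mu,d}$ be the stack of negative bundles of rank $n$ and degree $-d$ with flags of type $\mu$. The link between degree and excess is the following.

\begin{lemma}\label{excess}
The rings $R^{\fS_\mu}$ and its subspace $R^{\fS_\mu}_{\le d}$ have the same image in $H^*(\fB_{\mu,d})$.
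\end{lemma}

\begin{proof}
For $E$ negative we have $H^0(E(-1))=0$, so the spaces $Q(E)=H^1(E(-1))$ form a vector bundle $Q$ of rank $d$. By Grothendieck--Riemann--Roch, $\gamma_m=-\ch_{m-1}(Q)$. The $\gamma_m$'s are thus multiples of power sums in $d$ variables, and every symmetric polynomial in $d$ variables is a linear combination of products of at most $d$ power sums.
\end{proof}

\section{Negative bundles with a nilpotent endomorphism}\label{secnil}

Let $\cC_{\mu,d}$ be the stack of pairs $(E,\theta)$, where $E\in\fB_{\mu,d}$ and $\theta$ is an endomorphism of $E$ preserving the flags. Let $\cN_{\mu,d}$ be the closed substack where $\theta$ is nilpotent. This is where Macdonald polynomials come in.

\begin{theorem}[{\cite[Section 5]{Me2}}]\label{count}
Over any finite field $\mathbb F_q$, and for any distinct rational points $p_1,\dots,p_k$,
$$
\sum_{d\ge0}t^d\sum_{(E,\theta)\in\cN_{\mu,d}(\mathbb F_q)}\frac1{|\mathrm{Aut}(E,\theta)|}
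=\langle\Omega,\,h_{\mu^1}(X_1)\cdots h_{\mu^k}(X_k)\rangle .
$$
\end{theorem}

\begin{proposition}\label{pure}
Over $\C$, the group $H^i_c(\cN_{\mu,d})$ is pure of weight $i$ and vanishes for $i$ odd. Moreover,
$$
\sum_{i,d}\dim H^{2i}_c(\cN_{\mu,d})\,q^it^d=\langle\Omega,\,h_{\mu^1}(X_1)\cdots h_{\mu^k}(X_k)\rangle .
$$
\end{proposition}

\begin{proof}
Once purity is known, the other claims follow from Theorem~\ref{count} and Katz's theorem on polynomial point counts \cite[Appendix]{HRV}.

Bundles with flags are the locally free objects in the abelian category of coherent sheaves on a weighted projective line \cite{GL,CB}. In that category $\mathrm{Ext}^2$ vanishes. Call an object negative if it is locally free and its underlying bundle is negative. Subobjects and extensions of negative objects are negative.

To $(E,\theta)$ we associate the chain
$$
K_1\supseteq K_2\supseteq\cdots\supseteq K_n,\qquad K_j=\ker\theta\cap\im\theta^{j-1}.
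$$
Since $E$ is an iterated extension of the $K_j$'s, it is negative if and only if $K_1$ is. Stratify $\cN_{\mu,d}$ so that the cokernels of the $\theta^j$'s are flat with fixed numerical classes. There are finitely many strata, and by semicontinuity they can be ordered so that the unions of the first ones are closed. By the long exact sequences, it suffices to show that each stratum $\mathcal S$ has pure compactly supported cohomology. Let $\cK$ be the stack of all chains with $K_1$ negative and with the numerical classes prescribed by $\mathcal S$.

We first compare $\mathcal S$ with $\cK$, following \cite{Sch}. Let $E'=\im\theta$ and $\theta'=\theta|_{E'}$. The chain of $(E',\theta')$ is $K_2\supseteq K_3\supseteq\cdots$. Suppose that $(E',\theta')$ and the inclusion $K_2\subseteq K_1$ are given. Pushing out $0\to K_2\to E'\to\im\theta'\to0$ yields an extension of $\im\theta'$ by $K_1$. To give $(E,\theta)$ is the same as to give an extension $0\to K_1\to E\to E'\to0$, together with an identification of its restriction to $\im\theta'\subseteq E'$ with this pushout. Indeed, the identification provides an injection $E'\to E$, and $\theta$ is the composition $E\to E'\to E$.

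Since $\mathrm{Ext}^2=0$, such data exist, and they form a torsor under the groupoid of extensions of $E'/\im\theta'$ by $K_1$. In families, this is a torsor under a vector bundle stack. By induction on the length of the chain, $\mathcal S\to\cK$ is a composition of such torsors. Hence $H_c^*(\mathcal S)$ and $H^*_c(\cK)$ agree up to an even shift and the corresponding Tate twist.

The stack $\cK$ is smooth, again because $\mathrm{Ext}^2=0$. It thus suffices to show that $H^i(\cK)$ is pure. The dual of the bundle underlying $K_1$ is globally generated and has no $H^1$. The maps from that bundle to $\cO^{\oplus N}$ therefore form a vector bundle over $\cK$, in which the non-injective maps have codimension at least $N-n+1$. Let $\cK^{(N)}$ be the open substack of injective maps. It is smooth, and $H^i(\cK)=H^i(\cK^{(N)})$ for $N$ large.

Now, every subsheaf of $\cO^{\oplus N}$ is negative. Hence $\cK^{(N)}$ parametrizes systems of nested subsheaves of $\cO^{\oplus N}$ subject to closed conditions only, and is a closed subscheme of a product of Quot schemes. Being smooth and projective, it has pure cohomology.
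\end{proof}

Fix a point $\infty\notin D$. Twisting by $\cO(-N\infty)$ embeds $\cN_{\mu,d}$ as an open substack of $\cN_{\mu,d+nN}$.

\begin{corollary}\label{inject}
The map $H_c^i(\cN_{\mu,d})\to H_c^i(\cN_{\mu,d+nN})$ is injective.
\end{corollary}

\begin{proof}
Its kernel is pure of weight $i$. It is also a quotient of $H_c^{i-1}$ of the complement, whose weights are at most $i-1$.
\end{proof}

\section{Definition of the spaces $V_{n,d}$}\label{secV}

In this section the flags are complete. Let $\chi$ be the map which sends $(E,\theta)\in\cC_d$ to the eigenvalues $(\theta_a)_{a\in I}$ of $\theta$ on the graded pieces of the flags, together with the characteristic polynomial of $\theta$ on $Q(E)$.

A \emph{weighted partition} $\pi$ is a set of pairs $(B_j,d_j)$, $1\le j\le r$, where the $B_j$'s are nonempty balanced sets that partition $I$, and the $d_j\geq0$ are integers with sum $d$. We let $n_j=|B_j|/k$. Let $T_\pi\simeq\C^r$ be the set of points at which $\theta_a=\tau_j$ for $a\in B_j$ and the polynomial is $\prod_j(z-\tau_j)^{d_j}$. Let $T_\pi^\circ\subseteq T_\pi$ be the open subset where the $\tau_j$'s are distinct. Decomposing $E$ into generalized eigenbundles shows that $\chi$ takes its values in
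$$
T=\bigcup_\pi T_\pi=\bigsqcup_\pi T^\circ_\pi .
$$
The smallest stratum, which corresponds to $r=1$, is a line denoted by $\Delta$. We set $\cH^m=R^m\chi_!\Q$.

The same decomposition gives $\chi^{-1}(T^\circ_\pi)\simeq T^\circ_\pi\times\prod_j\cN_{n_j,d_j}$, where $\cN_{n,d}$ stands for the stack with complete flags in rank $n$. The sheaf $\cH^m$ is therefore constant on each $T^\circ_\pi$. By Proposition~\ref{pure}, it vanishes for $m$ odd.

More generally, for a nonempty proper balanced set $B$, let $T[B]\subset T$ be the open subset where no eigenvalue indexed by $B$ is equal to an eigenvalue indexed by $I\setminus B$. These open subsets cover $T\setminus\Delta$. Over $T[B]$, the bundle, its flags and $\theta$ split canonically into two summands. Consequently,
\begin{equation}\label{factor}
\chi\ \text{ is, over } T[B], \text{ the restriction of }\ \bigsqcup_{d'+d''=d}\chi_{B,d'}\times\chi_{I\setminus B,d''}.
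\end{equation}

The complex $R\chi_!\Q$ is obtained by pulling back the Grothendieck--Springer sheaf along each of the maps $\theta\mapsto\theta(p_i)$, and then pushing forward. It is thus $\fS$-equivariant. We will use three standard properties of the Springer action \cite{BM,Lu}.
\begin{enumerate}
\item[(S1)] Taking $\fS_\mu$-invariants replaces complete flags by flags of type $\mu$, without a shift in degree.
\item[(S2)] The action is compatible with the decomposition \eqref{factor}.
\item[(S3)] It is compatible with the cup product by $R$, that is, $\sigma(rv)=\sigma(r)\sigma(v)$.
\end{enumerate}
For an evenly graded $\fS$-module $V$, let $\Frob V=\sum_iq^i\Frob V^{2i}$ be its Frobenius series in the alphabets $X_1,\dots,X_k$. The stalk of $\cH$ at the origin is $H_c^*(\cN_{n,d})$. From (S1) and Proposition~\ref{pure}, we get
\begin{equation}\label{stalk}
1+\sum_{n\ge1,\ d\ge0}t^d\Frob H^*_c(\cN_{n,d})=\Omega .
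\end{equation}

\begin{definition}
We let $V^m_{n,d}\subseteq H^m_c(\cN_{n,d})$ be the space of germs at the origin of sections of $\cH^m$ supported on $\Delta$. A sheaf on $T$ is said to be \emph{split} if it is a finite direct sum of constant sheaves $\Q_{T_\pi}$.
\end{definition}

Observe that $V_{n,d}=\bigoplus_mV^m_{n,d}$ is both an $R$-module and an $\fS$-module. We will prove the following statement by induction on $n$.
\begin{quote}
$P(n)$: For all $d$ and $m$, the sheaf $\cH^m$ in rank $n$ is split, and $\Frob V_{n,d}$ is the coefficient of $t^d$ in the part of degree $n$ of $\Log\Omega$.
\end{quote}

\begin{proposition}\label{sequence}
Assume $P(n')$ for all $n'<n$. There are then $\fS$-equivariant exact sequences
\begin{equation}\label{four}
0\to V^m_{n,d}\otimes\Q_\Delta\to\cH^m\xrightarrow{\ \rho\ }\mathcal D^m\to\bar V^m_{n,d}\otimes\Q_\Delta\to0,
\end{equation}
where $\mathcal D^m$ is a direct sum of sheaves $\Q_{T_\pi}$ with $T_\pi\ne\Delta$, and $\bar V_{n,d}$ is evenly graded. The series $\Frob V_{n,d}-\Frob\bar V_{n,d}$ is the coefficient of $t^d$ in the part of degree $n$ of $\Log\Omega$. If $\bar V_{n,d}=0$ for all $d$, then $P(n)$ holds.
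\end{proposition}

\begin{proof}
For $T_\pi\ne\Delta$, let $\cH^m_\pi$ be the fibre of the constant sheaf $\cH^m|_{T^\circ_\pi}$. Let $V^m_\pi\subseteq\cH^m_\pi$ be the space of germs supported on $T_\pi$. By \eqref{factor}, the K\"unneth formula and the hypothesis, $\cH^m$ is split on each $T[B]$, and $V_\pi=\bigotimes_jV_{n_j,d_j}$. More precisely, near any point outside $\Delta$ we have
$$
\cH^m\simeq\mathcal D^m:=\bigoplus_{T_\pi\neq\Delta}V^m_\pi\otimes\Q_{T_\pi}.
$$

Choose projections $\cH^m_\pi\to V^m_\pi$, in an $\fS$-equivariant way. The underived direct image of a constant sheaf on $T^\circ_\pi$ is the constant sheaf on $T_\pi$. By adjunction, the projections thus define a global map $\rho:\cH^m\to\mathcal D^m$.

A nonzero local map $\Q_{T_\pi}\to\Q_{T_{\pi'}}$ can only exist if $T_{\pi'}\subseteq T_\pi$. Near a point outside $\Delta$, the map $\rho$ is therefore triangular with identity maps on the diagonal, and so it is an isomorphism. Its kernel and cokernel are then supported on $\Delta$. They are constant there, since $\cH^m$ and $\mathcal D^m$ are. As $\mathcal D^m$ has no nonzero section supported on $\Delta$, the kernel is $V^m_{n,d}\otimes\Q_\Delta$. This gives \eqref{four}.

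Now take stalks at the origin. By (S2), the Frobenius series of $\bigoplus_\pi\bigotimes_jV_{n_j,d_j}$ is the relevant coefficient of
$$
\Exp\Bigl(\sum_{n'<n,\ d'\geq0}t^{d'}\Frob V_{n',d'}\Bigr).
$$
No sign appears because all degrees are even. Comparing with \eqref{stalk} gives the formula for $\Frob V_{n,d}-\Frob\bar V_{n,d}$.

Finally, suppose that $\bar V_{n,d}=0$. A projection $\cH^m|_\Delta\to V^m_{n,d}\otimes\Q_\Delta$ then splits \eqref{four}, so that $\cH^m$ is split.
\end{proof}

\section{Properties of the spaces $V_{n,d}$}\label{secconn}

Given generic $(\hbar,\xi)$ of type $\mu$, consider the function on $\cC_{\mu,d}$ defined by
$$
f(E,\theta)=\sum_{a\in I}\xi_a\theta_a-\hbar\,\tr\bigl(\theta\,|\,Q(E)\bigr).
$$
It is well defined since $\xi$ is constant on blocks, and it is linear in $\theta$. Let $\cC^+_{\mu,d}$ be the closed subset where $\operatorname{Re}f\ge0$.

\begin{lemma}\label{reduction}
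There are $R^{\fS_\mu}$-linear isomorphisms
$$
H_c^m(\cC^+_{\mu,d})\simeq H_c^{m+2\delta_\mu-2}(\fM^-_{\mu,d}),
$$
compatible with restriction to open substacks of $\fB_{\mu,d}$ and the corresponding extensions by zero.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the sheaf of endomorphisms of $E$ preserving the flags. Let $\mathcal P'$ be the sheaf of logarithmic Higgs fields whose residues preserve the flags and act by zero on their graded pieces. The sheaves $\mathcal P$ and $\mathcal P'$ are Serre dual, and $\chi(\mathcal P')=\delta_\mu-1$.

Take $N$ large. The $\hbar$-connections with the prescribed residues along $D$ and a pole of order at most $N$ at $\infty$ form an affine bundle $\mathcal A\to\fB_{\mu,d}$, modelled on $H^0(\mathcal P'(N\infty))$. Let $\mathcal J$ be the vector bundle with fibres $H^0(\mathcal P/\mathcal P(-N\infty))$. It contains $\cC_{\mu,d}$ as a closed substack, and $\rk\mathcal A-\rk\mathcal J=\delta_\mu-1$. On the fibre product of $\mathcal A$ and $\mathcal J$, set
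$$
F(\nabla,\theta)=-\operatorname{Res}_\infty\tr\bigl(\theta\cdot\mathrm{pol}\,\nabla\bigr),
$$
where $\mathrm{pol}\,\nabla$ is the polar part of $\nabla$ at $\infty$.

For fixed $\nabla$, the function $F$ is linear in $\theta$, and it vanishes identically if and only if $\nabla\in\fM^-_{\mu,d}$. For fixed $\theta$, it is affine in $\nabla$. By Serre duality, it is constant if and only if $\theta$ extends to a global section of $\mathcal P$, that is, lies in $\cC_{\mu,d}$. We claim that its value, which does not change when $N$ increases, is then $f(E,\theta)$ (compare with \cite{CB}).

By linearity, it suffices to check the claim when $\theta$ is idempotent or nilpotent. If $\theta$ projects onto a summand of degree $-d'$ indexed by $B$, we choose $\nabla$ preserving the decomposition. The residue theorem then gives $F=\xi(B)-\hbar d'=f$. If $\theta$ is nilpotent, we choose $\nabla$ preserving the subbundles $\ker\theta^j$. This is possible for $N$ large, because the filtration splits over $\PP^1\setminus\infty$ compatibly with the flags. We then have $F=0=f$.

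A closed real half-space has no compactly supported cohomology. Let $\mathcal Y$ be the locus where $\operatorname{Re}F\ge0$. Projecting $\mathcal Y$ to $\mathcal A$ and to $\mathcal J$, we obtain
$$
H_c^{m-2\rk\mathcal J}(\fM^-_{\mu,d})\simeq H^m_c(\mathcal Y)\simeq H^{m-2\rk\mathcal A}_c(\cC^+_{\mu,d}).
$$
Both isomorphisms are constructed over $\fB_{\mu,d}$, which gives the stated compatibilities.
\end{proof}

\begin{proposition}\label{identify}
Assume $P(n')$ for all $n'<n$, and let $(\hbar,\xi)$ be generic of type $\mu$. For all $i$, there are isomorphisms
$$
H_c^{2i+2\delta_\mu}(\fM^-_{\mu,d})\simeq(V^{2i}_{n,d})^{\fS_\mu},\qquad
H_c^{2i+2\delta_\mu+1}(\fM^-_{\mu,d})\simeq(\bar V^{2i}_{n,d})^{\fS_\mu}.
$$
The first one is $R^{\fS_\mu}$-linear, and is induced by restriction to the locus where $\theta$ has a single eigenvalue.
\end{proposition}

\begin{proof}
Pull $f$ back to the stack with complete flags. There it comes from a function on $T$, whose restriction to $T_\pi$ is $\sum_j\tau_j\,(\xi(B_j)-\hbar d_j)$. This linear form vanishes on $\Delta$. By genericity, it is nonzero on every other $T_\pi$.

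Let $T^+\subseteq T$ be the subset where $\operatorname{Re}f\geq0$. Each $T_\pi\neq\Delta$ meets $T^+$ in a half-space, so that $H^*_c(T^+,\mathcal D^m)=0$. From \eqref{four}, the only nonzero groups $H_c^p(T^+,\cH^m)$ are then
$$
H_c^2(T^+,\cH^m)=V^m_{n,d},\qquad H^3_c(T^+,\cH^m)=\bar V^m_{n,d}.
$$
The first equality is induced by restriction to $\Delta$. The Leray spectral sequence of $\chi$ has only two adjacent columns, and so it degenerates. It remains to take $\fS_\mu$-invariants, using (S1), and to apply Lemma~\ref{reduction}.
\end{proof}

The right-hand sides in Proposition~\ref{identify} depend neither on $\hbar$ nor on $\xi$. We can thus transfer information from Higgs fields to connections.

\begin{proposition}\label{cyclic}
Assume $P(n')$ for all $n'<n$, and consider complete flags.
\begin{enumerate}
\item For all generic $(\hbar,\xi)$, the map $R\to H^{\rm even}(\fM^-_d)$ is surjective. Its kernel $J_d$ is independent of $(\hbar,\xi)$ and is stable under $\fS$. As an $\fS$-module, the graded dual $V_{n,d}^*$ is $R/J_d$ twisted by a linear character.
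\item The cohomology of $\fX$ vanishes in odd degrees.
\end{enumerate}
\end{proposition}

\begin{proof}
First take $\hbar=0$. For $N$ large, twisting by $\cO(-N\infty)$ identifies $\fM_d$ with $\fM^-_{d+nN}$ by \eqref{large}. The compatibilities in Lemma~\ref{reduction} and Proposition~\ref{identify} give a commutative square
$$
\begin{array}{ccc}
H_c^{2i+2\delta}(\fM^-_d)&\hookrightarrow&H_c^{2i}(\cN_{n,d})\\
\downarrow&&\downarrow\\
H_c^{2i+2\delta}(\fM_d)&\hookrightarrow&H_c^{2i}(\cN_{n,d+nN}).
\end{array}
$$
The right vertical map is injective by Corollary~\ref{inject}, and hence so is the left one. By Poincar\'e duality, $H^{\rm even}(\fM_d)\to H^{\rm even}(\fM^-_d)$ is surjective. From Theorem~\ref{generation}, we deduce that $V^*_{n,d}$ is a cyclic $R$-module, generated by an element $v$ dual to degree $2\delta-2$.

For any generic $(\hbar,\xi)$, the $R$-module $H^{\rm even}(\fM^-_d)$ is isomorphic to $V^*_{n,d}$, with $H^0$ corresponding to $\Q v$. It is therefore generated by $1$, and $J_d$ is the annihilator of $v$. The group $\fS$ acts on $\Q v$ by a character, so the remaining claims of (1) follow from (S3).

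For (2), take $d\ge kn^2$. When $\hbar=0$, the stack $\fM^-_d=\fM_d$ has no odd cohomology by Theorem~\ref{generation}. Hence $\bar V_{n,d}=0$, and the same vanishing holds when $\hbar=1$.
\end{proof}

\section{The main theorem for complete flags}\label{secfull}

\begin{proposition}\label{complete}
The statement $P(n)$ holds for all $n$. For complete flags, $\hbar=1$ and $\xi$ generic, the image of $R_{\le d}$ in $H^*(\fX)$ is $\bigoplus_jW_{2j+2d}H^{2j}(\fX)$, and it restricts isomorphically onto $H^*(\fM^-_d)$.
\end{proposition}

\begin{proof}
We proceed by induction on $n$, the hypothesis being empty when $n=1$. Fix the eigenvalues $\zeta$. Since the flags are complete, we can choose logarithms $\xi$ with any prescribed integer sum $d\ge0$. For every $j$, we have
\begin{equation}\label{chain}
\begin{aligned}
\sum_{e\le d}b(j,e)&=\dim H^{2j}(\fM^-_d)-\dim\bar V^{2(\delta-1-j)}_{n,d}\\
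&\le\dim H^{2j}(\fM^-_d)\\
&\le\dim\bigl(\text{image of }R_{\le d}\text{ in }H^{2j}(\fX)\bigr)\\
&\le\sum_{e\le d}w(j,e).
\end{aligned}
\end{equation}
The equality follows from Propositions~\ref{sequence} and~\ref{identify} and Poincar\'e duality, given that $\Log\Omega=\HH/((q-1)(1-t))$. The second inequality holds because $R_{\le d}$ spans $H^{\rm even}(\fM^-_d)$, by Proposition~\ref{cyclic}(1) and Lemma~\ref{excess}. The last one is Lemma~\ref{weights}.

By Proposition~\ref{cyclic}(2), we can apply Lemma~\ref{squeeze}. All the inequalities in \eqref{chain} are therefore equalities. The first one gives $\bar V_{n,d}=0$ for all $d$, so that $P(n)$ holds and $\fM^-_d$ has no odd cohomology. The other two give the remaining claims.
\end{proof}

\section{Arbitrary multiplicities}\label{secgen}

When the parts of $\mu$ have a common divisor, not every degree $d$ can be reached by a choice of logarithms. The inequalities needed in Lemma~\ref{squeeze} must then be obtained from complete flags, by keeping track of the action of $\fS$.

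Fix generic eigenvalues for complete flags, and choose logarithms with sum $d$. Let $I_d$ be the kernel of $R\to H^*(\fX)$. Let $\mathrm{in}(I_d)$ be the span of the components of highest excess of its elements. By Remark~\ref{hecke}, two of the ideals $I_d$ differ by a substitution $\gamma_m\mapsto\gamma_m+(\text{a polynomial in the }x_a)$. Hence $\mathrm{in}(I_d)$ does not depend on the logarithms. We let
$$
G=R/\mathrm{in}(I_d)=\bigoplus_{e\ge0}G_e,
$$
where $e$ is the excess. We write $\mathrm{sgn}$ for the product of the sign characters of the $k$ factors of $\fS$.

\begin{lemma}\label{graded}
The action of $\fS$ descends to $G$. For $e\le d$, the image of $R_{\le e}$ in $R/J_d$ is isomorphic to $G_0\oplus\cdots\oplus G_e$ as a graded $\fS$-module, and it is all of $R/J_d$ when $e=d$. Moreover, $V^*_{n,d}\simeq\mathrm{sgn}\otimes R/J_d$.
\end{lemma}

\begin{proof}
Proposition~\ref{complete} gives $R_{\le d}\cap J_d=R_{\le d}\cap I_d$ and $R_{\le d}+J_d=R$. Since $J_d$ is stable under $\fS$ and $d$ is arbitrary, the first two claims follow.

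It remains to identify the character in Proposition~\ref{cyclic} when $V_{n,d}\ne0$. Suppose that a simple transposition $s$ fixes the generator $v$, and let $\mu$ be such that $\fS_\mu=\{1,s\}$. Since $k\ge2$, some part of $\mu$ is equal to $1$, so that a very general $\xi$ of type $\mu$ with $\xi(I)=d$ is generic. We have $\delta=\delta_\mu+1$. Proposition~\ref{identify} then produces a nonzero class in $H_c^{4\delta_\mu}(\fM^-_{\mu,d})$. This is impossible, because the stack has dimension $2\delta_\mu-1$.
\end{proof}

By $P(n)$, the module $\mathrm{sgn}\otimes G_e$ thus accounts for the coefficient of $t^e$ in $\HH/(q-1)$. To be more precise,
\begin{equation}\label{bG}
b_\mu(j,e)=\dim\bigl(\mathrm{sgn}\otimes G_e^{\,2(j+\delta-\delta_\mu)}\bigr)^{\fS_\mu},
\end{equation}
where the superscript on $G_e$ is the cohomological degree.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $A_\mu$ be the product of the Vandermonde determinants of the blocks of $\mu$. It has degree $2(\delta-\delta_\mu)$ and excess $0$. The elements of $R$ that are antisymmetric under $\fS_\mu$ are those of $A_\mu R^{\fS_\mu}$.

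Let $\xi$ be generic of type $\mu$ with sum $d\geq0$. By Proposition~\ref{identify}, Lemma~\ref{graded} and the vanishing of $\bar V_{n,d}$, the stack $\fM^-_{\mu,d}$ has no odd cohomology, and
$$
H^*(\fM^-_{\mu,d})\simeq\text{the image of }A_\mu R^{\fS_\mu}\text{ in }R/J_d
$$
as $R^{\fS_\mu}$-modules. Under this isomorphism, $A_\mu$ corresponds to a generator of $H^0$. Hence $R^{\fS_\mu}\to H^*(\fM^-_{\mu,d})$ is surjective. By Lemma~\ref{graded} and \eqref{bG}, we have for $e\le d$ that
\begin{equation}\label{image}
\dim\bigl(\text{image of }R^{\fS_\mu}_{\le e}\text{ in }H^{2j}(\fM^-_{\mu,d})\bigr)=\sum_{e'\le e}b_\mu(j,e').
\end{equation}

Adding the same integer to all the logarithms at $p_1$ makes $d$ as large as we wish, without changing $\fX_\mu$. For $d\ge\max(e,kn^2)$, we have $H^*(\fM^-_{\mu,d})=H^*(\fX_\mu)$ by \eqref{large}. This shows that $\fX_\mu$ has no odd cohomology. Together with \eqref{image} and Lemma~\ref{weights}, it also gives
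$$
\sum_{e'\le e}b_\mu(j,e')\le\sum_{e'\le e}w_\mu(j,e')\qquad\text{for all }j\text{ and }e .
$$
We conclude from Lemma~\ref{squeeze} that $b_\mu=w_\mu$.

Now let $d\ge0$ be any degree obtained from a choice of logarithms. By Lemmas~\ref{excess} and~\ref{weights}, the space $W_{2j+2d}H^{2j}(\fX_\mu)$ surjects onto $H^{2j}(\fM^-_{\mu,d})$. By \eqref{image} with $e=d$ and the equality $b_\mu=w_\mu$, these two spaces have the same dimension. The restriction map is thus an isomorphism.

The cohomology of $\fM^-_{\mu,d}$ is pure, since it is generated by Chern classes of algebraic vector bundles, namely the graded pieces of the flags and $Q$. Removing the factor $\Q[u]$ in \eqref{gerbe} gives the statements about $M^-_\xi$. Finally, \eqref{poincare} follows by Poincar\'e duality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{strata}]
A subsheaf of a negative bundle is negative, so that $U_{d-1}\subseteq U_d$. These open subsets exhaust $M$ by \eqref{large}. The first claim is a restatement of Theorem~\ref{main}.

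The map $H^*(U_d)\to H^*(U_{d-1})$ is surjective, and its kernel is isomorphic to $W^{(d)}/W^{(d-1)}$. Dually, $H^*_c(U_{d-1})\to H^*_c(U_d)$ is injective. By the long exact sequence, its cokernel is $H^*_c(U_d\setminus U_{d-1})$. The other claims then follow from Theorem~\ref{main}.
\end{proof}

\begin{example}
Let $n=2$ with complete flags. For $k=4$, we have $\HH_\mu=q+4+t$ \cite[Section 1.5]{HLV}, and $\cM$ is the Fricke cubic surface. The open subset $U_0$ is the quiver variety of type $\tilde D_4$, with Poincar\'e polynomial $q^2+4q$. Its complement has Poincar\'e polynomial $q$, and accounts for the unique class of weight $4$ in $H^2(\cM)$.

For $k=5$, we have
$$
\HH_\mu=(q^2+5q+11)+(q+5)\,t+t^2 .
$$
The fourfold $M$ thus has three strata with nonzero cohomology. Their Poincar\'e polynomials are $q^4+5q^3+11q^2$, $q^3+5q^2$ and $q^2$.
\end{example}

\begin{remark}
The filtration $U_\bullet$ depends on the logarithms. It would be interesting to know whether the intersections of the open subsets obtained from different choices are governed by the $m$-symmetric Macdonald polynomials of \cite{La}, in the way that a single one is governed by \eqref{kernel}. We leave this as a question.
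\end{remark}

\appendix

\section{The weights of the tautological classes}\label{app}

We adapt Shende's argument \cite{She} to the presence of punctures.

\begin{proof}[Proof of Lemma~\ref{weights}]
The weight filtration is multiplicative. It thus suffices to show that the $\fS_\mu$-symmetric polynomials in the $x_a$'s have weight equal to their degree, and that $\gamma_m\in W_{2m}H^{2m-2}(\fX_\mu)$.

Let $\mathcal V_{i,r}$ be the eigenbundles of the monodromy around $p_i$, taken at a base point near $p_i$. They are algebraic vector bundles on $\fX_\mu$. Write $\xi_{i,r}$ and $\zeta_{i,r}$ for the values of $\xi$ and $\zeta$ on the corresponding block. Since the exponents are non-resonant, near $p_i$ the universal connection is a direct sum
\begin{equation}\label{local}
(E,\nabla)\simeq\bigoplus_r\mathcal V_{i,r}\boxtimes\Bigl(\cO,\ d+\xi_{i,r}\frac{dz}z\Bigr).
\end{equation}
The graded pieces of the flags are therefore topologically isomorphic to the $\mathcal V_{i,r}$'s. This proves the first assertion.

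Let $\Sigma^\circ$ be the complement in $\PP^1$ of small open discs around the $p_i$'s, and let $S_i$ be its boundary circles. We triangulate it, and regard it as a simplicial scheme whose components are points. Let $Z_i$ be the torus with one factor $\C^*$ for each part of $\mu^i$, and let $D_i$ be a triangulated disc bounded by $S_i$. Let $\Sigma$ be the homotopy colimit of the diagram formed by the maps
$$
\Sigma^\circ\longleftarrow S_i\xrightarrow{\ \zeta_i\times\mathrm{id}\ }Z_i\times S_i\xleftarrow{\ 1\times\mathrm{id}\ }S_i\longrightarrow D_i\qquad(1\le i\le k).
$$
It is a simplicial scheme whose components are points and tori.

There is an algebraic vector bundle $\mathcal E$ on $\Sigma\times\fX_\mu$, defined as follows. Over $\Sigma^\circ$, it is the universal local system. Over $Z_i\times S_i$, it is $\bigoplus_r\mathcal V_{i,r}$, with monodromy around $S_i$ acting on $\mathcal V_{i,r}$ by the $r$-th coordinate of $Z_i$. Over $D_i$, it is constant. By \cite[Section 9.1]{De2}, we have $\ch_m(\mathcal E)\in W_{2m}H^{2m}(\Sigma\times\fX_\mu)$. Since $H^*(\Sigma)$ has non-negative weights, the slant product of $\ch_m(\mathcal E)$ with any homology class of $\Sigma$ lies in $W_{2m}H^*(\fX_\mu)$.

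The paths $s\mapsto(\exp(-2\pi\sqrt{-1}\,s\,\xi_{i,r}))_r$ join $1$ to $\zeta_i$ in $Z_i$. Together with $\Sigma^\circ$ and the discs $D_i$, they define a continuous map from $\PP^1$ to the realization of $\Sigma$. By \eqref{local}, the pullback of $\mathcal E$ along this map is topologically isomorphic to $E$. Hence $\gamma_m$ is one of these slant products.
\end{proof}

\end{document}
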